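# Holomorphic mappings between real algebraic sets: algebraicity and approximation without minimality

Claude

*Autonomous unpublished manuscript*

**Contents**

- §0. Introduction
- §1. First integrals of a real algebraic generic manifold
- §2. Neighborhoods of nodal curves
- §3. First integrals in codimension at most two
- §4. An example, and proofs of Theorems 1 through 4

**Abstract.** We characterize the irreducible real algebraic sets in $\mathbb C^N$ for which every local biholomorphism onto a real algebraic set is algebraic. We then show that holomorphic mappings from a real algebraic CR manifold into real algebraic sets admit algebraic approximations, at every point, if the generic CR orbit has codimension at most two. In particular, biholomorphic equivalence implies algebraic equivalence for CR submanifolds of $\mathbb C^N$ with $N\le4$. These bounds are sharp: we construct two generic real algebraic submanifolds of $\mathbb C^5$ that are biholomorphically, but not algebraically, equivalent.

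## 0. Introduction

A germ of a meromorphic function is *algebraic* if it is algebraic over the field of rational functions. A real analytic submanifold of $\mathbb C^N$ is *real algebraic* if it has algebraic local defining functions or, equivalently, lies locally in a real algebraic set of the same dimension. The terms *CR*, *generic*, *minimal*, *CR orbit* and *holomorphically nondegenerate* are used as in [BER1].

Let $A\subset\mathbb C^N$ be an irreducible real algebraic set, and let $A_{\rm reg}$ be the set of points where $A$ is a real analytic manifold of dimension $\dim A$. Baouendi, Ebenfelt and Rothschild [BER1] introduced two conditions.

1. $A$ is holomorphically nondegenerate on a nonempty open subset of $A_{\rm reg}$.
2. No nonconstant germ of an algebraic holomorphic function, at any point of $A$, is real on $A$.

They showed that (2) means that $A$ is generic and minimal somewhere, and that (1) and (2) imply the following property.

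**(P)** Every germ, at a point of $A_{\rm reg}$, of a holomorphic map $H:\mathbb C^N\to\mathbb C^N$ with $\operatorname{Jac}H\not\equiv0$ that sends $A$ into a real algebraic set of the same dimension is algebraic.

They obtained the necessity of minimality only for weighted homogeneous $A$. Our first result gives the exact condition. We write $\mathfrak{hol}(A,p)$ for the space of germs at $p$ of holomorphic vector fields whose real parts are tangent to $A$.

**Theorem 1.** *An irreducible real algebraic set $A\subset\mathbb C^N$ has property* (P) *if and only if either* (1) *and* (2) *both hold, or*

3. *$\mathfrak{hol}(A,p)=\{0\}$ for every $p\in A_{\rm reg}$.*

*If neither alternative holds, some nonalgebraic germ of a biholomorphism fixes a point of $A_{\rm reg}$ and maps $A$ into itself.*

A weighted homogeneous set never satisfies (3), because of its Euler field. For a nowhere minimal manifold with $\mathfrak{hol}(M,p)=0$, see [BER2, §4].

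For a connected real algebraic CR manifold $M$, let $q(M)$ be the least codimension in $M$ of a CR orbit. It is attained outside a proper real algebraic subset. For generic $M$, condition (2) says that $q(M)=0$. When $q(M)\le2$, it is enough to impose (2) at the one point under consideration.

**Theorem 2.** *Let $M\subset\mathbb C^N$ be a connected, generic, holomorphically nondegenerate real algebraic submanifold with $q(M)\le2$, and let $p\in M$. Suppose that no nonconstant algebraic holomorphic germ at $p$ is real on $M$. Then every germ at $p$ of a holomorphic map $H:\mathbb C^N\to\mathbb C^N$ with $\operatorname{Jac}H\not\equiv0$ that sends $M$ into a real algebraic set of dimension $\dim M$ is algebraic.*

For example, Theorem 2 applies at the origin to the nowhere minimal manifold $\{\operatorname{Im}w_j=|z|^2\operatorname{Re}w_j,\ j=1,2\}\subset\mathbb C^3$, which does not have property (P).

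When nonalgebraic maps exist, one asks whether they can be replaced by algebraic ones. Following Mir [M1], we say that $M$ has the *Nash–Artin approximation property* if the following holds for all $p\in M$, all real algebraic sets $S\subset\mathbb C^N\times\mathbb C^{N'}$ and all $\ell$. Every holomorphic germ $f$ at $p$ whose graph over $M$ lies in $S$ agrees to order $\ell$ with an algebraic holomorphic germ whose graph over $M$ lies in $S$.

**Theorem 3.** *Every connected real algebraic CR submanifold $M\subset\mathbb C^N$ with $q(M)\le2$ has the Nash–Artin approximation property. So does every real algebraic CR submanifold of CR codimension at most $3$, and every one in $\mathbb C^N$ with $N\le4$. For all these manifolds, a real algebraic germ that is biholomorphically equivalent to $(M,p)$ is algebraically equivalent to it.*

None of the three bounds can be improved.

**Theorem 4.** *There are generic, holomorphically nondegenerate real algebraic submanifolds $M,M'\subset\mathbb C^5$ through $0$, of codimension $4$ and with $q(M)=3$, whose germs at $0$ are biholomorphically equivalent but not algebraically equivalent. In particular, $M$ does not have the Nash–Artin approximation property.*

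We now recall earlier work. The theorem of [BER1] goes back to Webster's theorem for Levi nondegenerate hypersurfaces [W]. It was extended to more general maps and targets in [Z], [CMS] and [Me], always for somewhere minimal sources.

Whether biholomorphic equivalence implies algebraic equivalence was asked in [BER3, §7]; see also the survey [M2]. Positive answers were given in [BMR] under minimality, and in [BRZ] and [LM] at points in general position. The Nash–Artin property was proved for connected, somewhere minimal manifolds by Meylan, Mir and Zaitsev [MMZ1], [MMZ2]. Mir [M1] proved it for manifolds whose CR orbits have constant dimension, and deduced it for all hypersurfaces. Rond [R1], [R2] answered both questions negatively for Bishop surfaces, which are not CR. For CR manifolds, both questions remained open at points of a nowhere minimal manifold where the orbit dimension drops. Theorems 3 and 4 concern these points. We do not know whether Theorem 2 holds for $q(M)\ge3$.

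Several ideas below come from earlier papers.

- Proposition 1.2.1 extends to arbitrary points the algebraic dependence results of [MMZ1] and [M1], and it rests on the Segre sets of [BER1].
- Nested approximation was first used in this subject in [LM].
- Multiplying an infinitesimal automorphism by a first integral is a device from [BER2].
- Proposition 2.1.1 is due to Ueda [U] for smooth curves, and we follow his strategy. Koike [Ko] treated nodal curves whose dual graph is a tree and whose Ueda class is nonzero on each component; we need the general case. For cuspidal curves see [KU].
- The example is modeled on Serre's observation that a nontrivial algebraic line bundle on the universal vector extension of an elliptic curve can be analytically trivial (see [H, Ch. VI, §3]). Here the curve degenerates to a cusp.

In §1 we reduce the study of a mapping to that of the meromorphic functions that are constant on CR orbits. In §3 we describe these functions when $q\le2$, using the result on surfaces proved in §2. The example occupies §§4.1–4.2, which can be read independently of §§1–3. The theorems are proved in §4.3.

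## 1. First integrals of a real algebraic generic manifold

### 1.1. Preliminaries

Let $M\subset\mathbb C^N$ be a germ at $0$ of a real algebraic generic submanifold of codimension $d$, and put $q=q(M)$. We use algebraic normal coordinates $Z=(z,w)$ and $\zeta=(\chi,\tau)$. The complexification $\mathcal M$ of $M$ is then given by
$$w=Q(z,\chi,\tau),\qquad Q(z,0,\tau)=Q(0,\chi,\tau)=\tau .$$
Let $\mathcal L_j=\partial/\partial\chi_j$ in the coordinates $(Z,\chi)$ on $\mathcal M$, and let $\tilde{\mathcal L}_j=\partial/\partial z_j$ in the coordinates $(z,\zeta)$.

Let $\mathbf M$ be the field of meromorphic germs on $\mathcal M$ at $0$. The involution $y^*(Z,\zeta)=\bar y(\zeta,Z)$ restricts to complex conjugation on $M$, and we call $y$ *real* if $y^*=y$. We consider the following subfields:

- $\mathbf F$, the meromorphic germs in $Z$; this is the common kernel of the $\mathcal L_j$;
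- $\mathbf K=\mathbf F\cap\mathbf F^*$, the *first integrals*; this is the common kernel of the $\mathcal L_j$ and the $\tilde{\mathcal L}_j$;
- $\mathbf N$, the elements algebraic over $\mathbb C(Z,\zeta)$, and $\mathbf K_0=\mathbf K\cap\mathbf N$.

Setting $\chi=0$ in $\tilde{\mathcal L}_jg=0$ shows that a first integral $g$ depends only on $w$. Restricting to $z=\chi=0$ then shows that, on $\mathbf K$, the involution $*$ is conjugation of Taylor coefficients.

We use the following form of the Wronskian criterion.

**Lemma 1.1.1.** *Let a field carry a set of derivations, with field of constants $\mathbf k$. Elements $y_1,\dots,y_m$ are linearly independent over $\mathbf k$ if and only if $\det(D_iy_j)\ne0$ for some products $D_i$ of the derivations, the empty product being allowed. Consequently, a subfield $\mathbf E$ stable under the derivations is linearly disjoint from $\mathbf k$ over $\mathbf E\cap\mathbf k$.*

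*Proof.* If all the determinants vanish, the vectors $(Dy_1,\dots,Dy_m)$ have a common annihilator $c\neq0$. Choose $c$ with as few nonzero entries as possible, one of them equal to $1$. Each derivative of $c$ is an annihilator with fewer nonzero entries, hence is zero. Thus $c$ is a relation over $\mathbf k$. The converse is clear. The last assertion follows because the criterion is the same in $\mathbf E$ as in the whole field. $\square$

For $P\in M$, let $X_P$ be the intrinsic complexification of the CR orbit of $P$. By [BER1, Theorem 2.2.1], $X_P$ is algebraic and contains the Segre sets of $P$. The Segre sets of order at least $d+1$ contain open subsets of $X_P$. For $P$ outside a proper analytic subset, $\dim X_P=N-q$.

**Lemma 1.1.2.** (a) *For $y\in\mathbf F^m$ and almost every $P\in M$ near $0$, the transcendence degree of $y$ over $\mathbf K$ equals that of $y|_{X_P}$ over $\mathbb C$.*

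(b) *There are real $h_1,\dots,h_q\in\mathbf K_0$ with $dh:=dh_1\wedge\dots\wedge dh_q\ne0$, and $\mathbf K=\{g\in\mathbf F:dg\wedge dh=0\}$.*

*Proof.* (a) First integrals are constant on the $X_P$, so a relation over $\mathbf K$ restricts to a nontrivial relation on almost every $X_P$. Conversely, the algebraic independence of a subfamily over $\mathbf K$ is expressed by the nonvanishing of countably many Wronskians of monomials. For almost every $P$, none of these vanishes at $P$. Since the $\mathcal L_j$ and $\tilde{\mathcal L}_j$ are tangent to the orbits, the restrictions are then independent over $\mathbb C$.

(b) By (a), $Z$ has transcendence degree $N-q$ over $\mathbf K$. By Lemma 1.1.1 applied to $\mathbf N$, the same is true over $\mathbf K_0$. The elements of $\mathbf K_0$ are algebraic over $\mathbb C(Z)$, so $\mathbf K_0$ has transcendence degree $q$ over $\mathbb C$. Let $h$ be a real transcendence basis. For almost every $P$, the $dh_i(P)$ span the conormal space of $X_P$. Hence $dg\wedge dh=0$ for $g\in\mathbf K$. Conversely, if $dg$ is a combination of the $dh_i$, then $\tilde{\mathcal L}_jg=0$ for all $j$. $\square$

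### 1.2. Algebraic dependence

Let $\mathbf E$ be the algebraic closure of $\mathbf F^*(Z)$ in $\mathbf M$. It contains $\mathbf N$ and $\mathbf K$, and it is stable under the $\mathcal L_j$.

**Proposition 1.2.1.** *Elements of $\mathbf F$ that are algebraically independent over $\mathbf K(Z)$ are algebraically independent over $\mathbf E$.*

*Proof.* By Lemma 1.1.1, $\mathbf E$ and $\mathbf F$ are linearly disjoint over $\mathbf D=\mathbf E\cap\mathbf F$. It therefore suffices to show that each $\varphi\in\mathbf D$ is algebraic over $\mathbf K(Z)$.

Applying $*$, we see that $\mathbf E^*$ and $\mathbf F^*$ are linearly disjoint over $\mathbf D^*$. Now $\varphi$ and $Z$ lie in $\mathbf E^*$, and $\varphi$ is algebraic over $\mathbf F^*(Z)$. Hence $\varphi$ is algebraic over $\mathbf D^*(Z)$. Repeating this argument and its conjugate, we find finite sets
$$\Phi_0=\{\varphi\},\quad\Phi_1\subset\mathbf D^*,\quad\Phi_2\subset\mathbf D,\quad\dots$$
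such that $\Phi_j$ is algebraic over $\mathbf N(\Phi_{j+1})$.

Fix an even $k\ge d+1$. Consider the algebraic manifold of chains $(Z^0,\zeta^1,Z^2,\dots,Z^k)$ whose consecutive pairs lie in $\mathcal M$. Each consecutive pair defines a submersion onto $\mathcal M$, and $Z^k$ is part of a coordinate system. So $\varphi(Z^0)$ is algebraic over the field generated by $\Phi_k(Z^k)$ and the algebraic functions of the chain.

Now fix $Z^k=P\in M$ outside a proper analytic subset. Then $\varphi(Z^0)$ is an algebraic function of the remaining coordinates, and $Z^0$ parametrizes the $k$th Segre set of $P$. Thus $\varphi|_{X_P}$ is algebraic. By Lemma 1.1.2(a), $\varphi$ is algebraic over $\mathbf K(Z)$. $\square$

### 1.3. A system of equations for a mapping

Let $f=(f_1,\dots,f_{N'})$ be a holomorphic germ at $0$. Renumber the components so that $f'=(f_1,\dots,f_r)$ is a transcendence basis of $\mathbf K(Z,f)$ over $\mathbf K(Z)$.

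Choose a minimal family $g=(g_1,\dots,g_m)$ of real first integrals such that $f$ is algebraic over $\mathbb C(Z,g,f')$. By minimality, $g$ is algebraically independent over $\mathbb C(Z)$, hence over $\mathbf K_0$. By Lemma 1.1.1 it is independent over $\mathbf N$. Proposition 1.2.1 and its conjugate now show that
$$(g,f',f'^*)\ \text{ is algebraically independent over }\mathbf N.\tag{1.3.1}$$

For $j>r$, let $R_j(Z,G,F',F_j)$ be an irreducible polynomial vanishing at $(Z,g,f',f_j)$. Then $\partial R_j/\partial F_j$ does not vanish there. If $m>0$, minimality also gives a $j$ for which $\partial R_j/\partial G_1$ does not vanish there. Put $R_j^*=\bar R_j(\zeta,G,F'^*,F_j^*)$.

**Proposition 1.3.1.** *There is $\Delta\in\mathbf N[G,F,F^*]$, with $\Delta(g,f,f^*)\ne0$, such that $\Delta\Pi$ belongs to the ideal $I$ generated by the $R_j$ and $R_j^*$ whenever $\Pi\in\mathbf N[F,F^*]$ and $\Pi(f,f^*)=0$.*

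*Proof.* Let $\mathfrak p\supset I$ be the prime ideal of all relations of $(g,f,f^*)$ over $\mathbf N$. By (1.3.1), the local ring of $\mathbf N[G,F,F^*]/I$ at $\mathfrak p$ is a localization of a finite algebra over the field $\mathbf N(G,F',F'^*)$. It is unramified, because the $\partial R_j/\partial F_j$ and their conjugates are not in $\mathfrak p$. So it is a field, and $\Delta\mathfrak p\subset I$ for some $\Delta\notin\mathfrak p$. $\square$

Thus the relations $\Pi=0$ persist for every solution $(\tilde g,\tilde f)$ of the equations $R_j=0$ for which $\tilde g$ is real on $M$ and $\Delta(\tilde g,\tilde f,\tilde f^*)\not\equiv0$.

**Corollary 1.3.2.** *Suppose that $f$ is not algebraic and that its graph over $M$ lies in a real algebraic set $S$. Near each point of $M$ outside a proper analytic subset there is a holomorphic family $f_\epsilon$, with $f_0=f$ and $\partial_\epsilon f_\epsilon|_{\epsilon=0}\not\equiv0$, whose graphs over $M$ lie in $S$ for small real $\epsilon$. If $r>0$, they do so for small complex $\epsilon$ as well.*

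*Proof.* We have $r+m>0$. Take a point at which $g$ is holomorphic and at which $\Delta$ and the $\partial R_j/\partial F_j$ are finite and nonzero. If $r>0$, replace $f_1$ by $f_1+\epsilon$. If $r=0$, replace $g_1$ by $g_1+\epsilon$. In both cases, solve $R_j=0$ for the $f_j$, $j>r$, by the implicit function theorem. When $r=0$, the derivative in $\epsilon$ is nonzero because some $\partial R_j/\partial G_1$ is. Now apply Proposition 1.3.1 to the equations of $S$. $\square$

## 2. Neighborhoods of nodal curves

### 2.1. The Ueda class

We use two standard facts about a compact connected curve $C=\bigcup C_i$ in a smooth complex surface (see [G], [BHPV]).

- A line bundle of positive degree on every $C_i$ has a metric of positive curvature near $C$.
- (Zariski's lemma) If a divisor $D$ with support $C$ and positive coefficients satisfies $D\cdot C_i=0$ for all $i$, then the intersection form is negative semidefinite, with kernel spanned by $D$.

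**Proposition 2.1.1.** *Let $C$ be a compact connected curve with simple normal crossings in a smooth complex surface $U$, and suppose that $\mathcal O(C)|_C$ is trivial. Then either $C$ is the zero set of a holomorphic function defined near $C$, or $C$ has a relatively compact neighborhood with smooth, strictly pseudoconcave boundary.*

The proof occupies the rest of §2.

Choose a smooth point of $C$ on each component. Cover a neighborhood of $C$ by two sets $U_0$ and $U_1$. Here $U_1$ is a union of disjoint bidiscs centered at the chosen points, $U_0$ is Stein [Si], and $C\cap U_0\cap U_1$ is a union of annuli. After shrinking, $C$ has defining functions $w$ on $U_0$ and $w_1$ on $U_1$ with $w_1/w=1$ on $C$. We use coordinates $(x,w_1)$ on each bidisc.

Write $w_1=w(1+ew^n)$ with $n\ge1$. Suppose the class of $e|_C$ in $H^1(C,\mathcal O)$ vanishes. Then $e=e_0-e_1$ on $C$, with $e_i$ holomorphic on $U_i$. Replacing $w$ and $w_1$ by $w(1+e_0w^n)$ and $w_1(1+e_1w_1^n)$ increases $n$.

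Suppose first that this process never stops. For every $n$, the equations $w=t$, $w_1=t$ define a deformation of $C$ in $U$ over $\mathbb C[t]/(t^{n+1})$ that is nontrivial to first order. The Douady space of $U$ has tangent space $H^0(C,\mathcal O)=\mathbb C$ at $C$, so it is a smooth curve there. The first-order deformation is a nowhere vanishing normal field. Hence the universal family maps isomorphically onto a neighborhood of $C$, and its parameter is a holomorphic function with zero set $C$.

We may therefore assume that
$$w_1^{-n}=w^{-n}+f(x,w),\tag{2.1.1}$$
where $f$ is holomorphic and $f(\cdot,0)$ has nonzero class in $H^1(C,\mathcal O)$.

### 2.2. A harmonic correction of $w^{-n}$

Glue $U_0$ to bidiscs with coordinates $(x,w)$ in place of $(x,w_1)$. This gives a proper family of curves $w:\mathcal C\to\{|w|<r_0\}$ with smooth total space and central fiber $C$. We use finitely many charts on $\mathcal C$, of two kinds.

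- At a smooth point of $C$, with coordinates $(x,w)$, put $T=\partial_x$, $E=w\partial_w$ and $\varrho=1$.
- At a node, with $w=xy$, put $T=x\partial_x-y\partial_y$, $E=x\partial_x$ and $\varrho=|x|+|y|$.

Off $C$, the fields $T$ and $E$ are holomorphic coordinate vector fields, with $Tw=0$ and $Ew=w$. "Derivatives" will mean derivatives in $T,E,\bar T,\bar E$. Put $\epsilon=1/\log(1/|w|)$.

**Lemma 2.2.1.** *For small $w\ne0$ there are smooth functions $\phi$ on $U_0$ and $\phi_1$ on the bidiscs of $\mathcal C$, with $\phi-\phi_1=f$, which have the following properties. We write $\phi$ for either of them.*

(a) *$\phi$ and its derivatives are bounded, and*
$$T\bar T\phi=0,\qquad T\phi,\ \bar T\phi=O(\varrho+\epsilon),\qquad E\bar T\phi,\ T\bar E\phi=O(\epsilon^2).$$
*In charts of the first kind, $E\phi$, $\bar E\phi$ and their derivatives are $O(\epsilon^2)$.*

(b) *There are $c>0$ and a fixed bidisc $O$ such that either $O$ is centered at a smooth point of $C$ and $|\bar T\phi|\ge c$ on $O$, or $O$ is centered at a node and $|\bar T\phi|\ge c\epsilon$ on $O$.*

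*Proof.* Choose a symplectic basis $\alpha_j,\beta_j$ of the homology of a nearby fiber such that the vanishing cycles are combinations of the $\alpha_j$. We recall the classical description of the degeneration ([F, Ch. III], [HN]). The column $\omega$ of $\alpha$-normalized abelian differentials extends to $w=0$ as a basis of sections of the relative dualizing sheaf. Its period $e_\nu$ along the $\nu$th vanishing cycle is an integer vector, and the period matrix is
$$\frac{\log w}{2\pi i}B+\tau_0(w),\qquad B=\sum_\nu e_\nu e_\nu^{t}.$$
Here $\tau_0$ is holomorphic, and $\operatorname{Im}\tau_0(0)$ is positive definite on $\ker B$.

The imaginary part of the period matrix is $Y=B/(2\pi\epsilon)+\operatorname{Im}\tau_0$. Write $Y$ in blocks according to the range and kernel of $B$. One sees that $Y^{-1}$, and $\epsilon^{-1}Y^{-1}k$ for $k$ in the range of $B$, are real analytic functions of $(w,\epsilon)$ at $(0,0)$.

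The cohomology classes with zero $\alpha$-periods come from $H^1(\mathcal C,\mathbb C)$. By Riemann's bilinear relations they give a frame of $R^1w_*\mathcal O$ dual to $\omega$. Hence $f=a-a_1$, where $a$ and $a_1$ are multivalued holomorphic functions on $U_0$ and on the bidiscs. Together they have zero $\alpha$-periods and a holomorphic vector $b(w)$ of $\beta$-periods. By (2.1.1), $b(0)\ne0$.

Let $J=\int\omega$, integrated along the fibers from a holomorphic section. Put
$$v=Y^{-1}b,\qquad\phi=a-v^t\operatorname{Im}J,\qquad\phi_1=a_1-v^t\operatorname{Im}J.$$
The periods cancel, so these functions are single valued.

In each chart, $J$ is a holomorphic function plus $(k\log w+k'\log x)/2\pi i$. The vectors $k,k'$ lie in the range of $B$, and $k'=0$ away from the nodes. Therefore
$$\phi=\sum_jc_j(w,\epsilon)u_j+c_0(w,\epsilon)\,\epsilon\log|x|,$$
where the $c_j$ are real analytic at $(0,0)$ and the $u_j$ are pluriharmonic across $C$. The last term occurs only at nodes. Since $Tu_j,\bar Tu_j=O(\varrho)$, $E\epsilon=\epsilon^2/2$ and $|w|=O(\epsilon^2)$, part (a) follows.

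For (b), note that $2|\bar T\phi|=|v^t\,\overline{\omega(T)}|$. If $v(0,0)\ne0$, then $v(0,0)^t\bar\omega$ is nonzero on some component of $C$, which gives the first case. Otherwise $v=\epsilon v_1+O(\epsilon^2)$, and $b(0)=\lim Yv=Bv_1/2\pi$. Hence $e_\nu^tv_1\ne0$ for some $\nu$. Near the corresponding node, $\omega(T)=\pm e_\nu/2\pi i+O(\varrho)$, which gives the second case. $\square$

We return to $U$. On the annuli, (2.1.1) gives $w^{-n}+\phi(x,w)=w_1^{-n}+\phi_1(x,w)$. By Lemma 2.2.1(a), the difference $\phi_1(x,w_1)-\phi_1(x,w)$ and its derivatives are $O(\epsilon^2|w|^n)$.

Using a cutoff in $x$, we patch $w^{-n}+\phi$ and $w_1^{-n}+\phi_1(x,w_1)$ to a smooth function $W$ on a punctured neighborhood of $C$. In the charts inside the annuli, write $w$ for $w_1$. Then in every chart
$$W=w^{-n}+\phi+O(\varrho\,\epsilon^2|w|^n),\tag{2.2.1}$$
and the same bound holds for the derivatives of the error.

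### 2.3. The pseudoconcave neighborhood

We work on the shell $r/2\le|w|\le2r$, where $r$ is small. All constants are independent of $r$. Put
$$R=r^{-n},\qquad\epsilon_0=1/\log(1/r),\qquad\mu=\epsilon\varrho^2+\epsilon^2.$$

**Lemma 2.3.1.** *There are a constant $K>0$ and a real function $\psi$ on the shell, bounded together with its first and second derivatives, such that $T\psi=O(\epsilon)$ and*
$$T\bar T\psi\ge\mu-K|\bar T\phi|^2 .$$

*Proof.* In the two cases of Lemma 2.2.1(b), let $A\subset O$ be the disc $\{x=0\}$, respectively $\{x+y=0\}$. By Zariski's lemma there are an integer $m>0$ and a divisor $V$ supported on $C$ with $(V+mA)\cdot C_i>0$ for all $i$. Let $\sigma$ be the canonical meromorphic section of $\mathcal O(V+mA)$, measured in a metric of positive curvature. Let $\kappa$ be a cutoff supported in $O$ and equal to $1$ near its center. In the two cases put, respectively,
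$$\psi_1=-\log|\sigma|^2+m\kappa\log|x|^2,$$
$$\psi_1=-\log|\sigma|^2+m\kappa\big(\log|x+y|^2+2\epsilon_0\log|x|\log|y|\big).$$
Then $\psi_1$ is smooth on the shell, $\psi_1=O(1/\epsilon)$, and its derivatives are bounded. Outside $O$ we have $T\bar T\psi_1\ge c\varrho^2$.

On $O$ we have $T\bar T\psi_1\ge c\varrho^2-O(1)$ in the first case. In the second case we have $T\bar T\psi_1\ge c\varrho^2-O(\epsilon)$. Indeed, $T\bar T(2\epsilon_0\log|x|\log|y|)=-\epsilon_0$. Moreover, where $d\kappa\ne0$, the expression in parentheses and its derivatives are $O(\epsilon)$, because $\log|x|+\log|y|=-1/\epsilon_0+O(1)$. In both cases Lemma 2.2.1(b) gives
$$T\bar T\psi_1\ge c\varrho^2-O(|\bar T\phi|^2/\epsilon).$$

Next let $\psi_2=\sum_i(\log|\sigma_i|)^2$, where $\sigma_i$ is the canonical section of $\mathcal O(C_i)$, measured in any metric. Then $\psi_2=O(\epsilon^{-2})$, its derivatives are $O(1/\epsilon)$, and
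$$T\bar T\psi_2\ge c-O(\varrho^2/\epsilon).$$
Take $\psi=K_1\epsilon_0\psi_1+K_2\epsilon_0^2\psi_2$ with $K_1\gg K_2\gg1$. $\square$

Put $\Phi=|W|^2+\psi/K$. By (2.2.1),
$$E\Phi=-n|w|^{-2n}(1+o(1)),\qquad T\Phi=O(R(\varrho+\epsilon)).$$
So $\{\Phi=R^2\}$ is a smooth compact hypersurface inside the shell. It bounds a neighborhood of $C$, which lies on the side $\Phi>R^2$. Its complex tangent is spanned by $\xi=T+sE$, with $s=O((\varrho+\epsilon)/R)$.

Lemma 2.2.1(a) and (2.2.1) give
$$\bar\xi W=\bar T\phi+O(1/R),\qquad\partial\bar\partial W(\xi,\bar\xi)=O\big((\varrho+\epsilon)\epsilon^2/R\big).$$
Therefore
$$\begin{aligned}\partial\bar\partial\Phi(\xi,\bar\xi)&\ge|\bar\xi W|^2-2|W|\,|\partial\bar\partial W(\xi,\bar\xi)|+K^{-1}T\bar T\psi-O(1/R)\\&\ge\mu/K-O\big((\varrho+\epsilon)\epsilon^2\big).\end{aligned}$$
Since $(\varrho+\epsilon)\epsilon^2=O(\epsilon^{1/2}\mu)$, this is positive for small $r$. The neighborhood is thus strictly pseudoconcave, and Proposition 2.1.1 is proved. $\square$

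We shall combine this with Andreotti's theorem [An]. If a connected complex surface contains a nonempty relatively compact open set with smooth, strictly pseudoconcave boundary, then any three meromorphic functions on the surface are algebraically dependent.

## 3. First integrals in codimension at most two

### 3.1. The space of leaves

For holomorphic germs $\eta=(\eta_1,\dots,\eta_k)$ vanishing at $0$, let $\mathbb C\{\eta\}$ be the ring of germs $a(\eta)$, where $a$ is a convergent power series.

**Proposition 3.1.1.** *Let $q\le2$, and let $h=(h_1,\dots,h_q)$ be algebraic meromorphic germs at $0\in\mathbb C^N$ with $dh\ne0$. Let $g$ be a meromorphic germ with $dg\wedge dh=0$. Then there are finitely many holomorphic germs $\eta$, vanishing at $0$ and algebraic over $\mathbb C(h)$, such that $g$ is algebraic over the field generated by $h$ and $\mathbb C\{\eta\}$.*

The case $q=0$ is trivial. If $q=1$, add two variables $s_1,s_2$ and put $h_2=s_1/s_2$. The resulting $\eta$ is holomorphic and annihilated by $s_1\partial_{s_1}+s_2\partial_{s_2}$, so it is independent of $s$. As $h_2$ is transcendental over the meromorphic germs in $Z$, this case follows from the case $q=2$. We assume $q=2$ from now on.

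The map $h$ is rational on an étale neighborhood $X$ of $0$. By flattening [RG], there are a smooth projective surface $S$ birational to $\mathbb P^2$ and a normal projective modification $\tilde X\to X$ such that $h:\tilde X\to S$ is a morphism with fibers of dimension $N-2$. After further blowups of $S$ and normalized base change, there is a simple normal crossing divisor $\Sigma\subset S$ with two properties. It contains every curve whose pullback is not reduced. It also contains the image of the fiber of $\tilde X$ over $0$, unless that image is $S$.

Kawamata's covering theorem [KMM, Theorem 1-1-1] gives a smooth Galois cover $S'\to S$ on which the preimage of $\Sigma$ has simple normal crossings. It can be chosen so that the ramification index along each component $\Sigma_i$ is divisible by all the multiplicities of $h^*\Sigma_i$. Let $X'$ be the normalization of a component of $\tilde X\times_SS'$. By Abhyankar's lemma, the equidimensional map $h':X'\to S'$ pulls reduced curves back to reduced divisors. Hence its critical set has codimension at least two.

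Let $E$ be a connected component of the fiber of $X'$ over $0$, and let $G$ be its stabilizer in the Galois group. Let $V\supset E$ be the corresponding component of the preimage of a small ball. Then $V/G$ is a normal modification of that ball, and therefore
$$H^1(V,\mathcal O)^G=H^1(V/G,\mathcal O)=0.\tag{3.1.1}$$

**Lemma 3.1.2.** *Near each point of $V$, the function $g$ is the pullback by $h'$ of a meromorphic germ on $S'$.*

*Proof.* Complete $h'$ to a finite map germ $(h',y)$ to $\mathbb C^N$. The derivations $\partial/\partial y_j$ annihilate $g$, so they annihilate the coefficients of its monic minimal polynomial. Thus $g$ is algebraic over the meromorphic germs on $S'$, and it defines a normal surface germ $Y$ that is finite over $S'$.

By normality, $h'$ factors through $Y$. The map to $Y$ is equidimensional, hence open. A ramification curve of $Y\to S'$ would therefore pull back to a critical divisor of $h'$. So $Y\to S'$ is unramified outside a point. Since a punctured ball in $\mathbb C^2$ is simply connected, it has degree one. $\square$

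The germs given by Lemma 3.1.2 lie in one component $U$ of the étalé space of meromorphic functions on $S'$. We obtain a local biholomorphism $\rho:U\to S'$ and a $G$-equivariant holomorphic lift $\hat h:V\to U$ of $h'$. The function $g$ descends to $U$. The compact connected analytic set $C=\hat h(E)$ is a point, a curve with simple normal crossings, or all of $U$.

### 3.2. Algebraic proper maps

**Lemma 3.2.1.** *Let $\rho:U\to S'$ be a local biholomorphism, and let $C\subset U$ be compact and connected. Suppose that $C$ is a point, or a curve with negative definite intersection matrix, or the zero set of a holomorphic function. Then near $C$ there is a holomorphic map $\eta$, algebraic over $\mathbb C(S')$, with $\eta^{-1}(0)=C$. Every meromorphic function $g$ near $C$ is algebraic over the field generated by $\mathbb C(S')$ and $\mathbb C\{\eta\}$.*

*Proof.* If $C$ is a point, take algebraic local coordinates for $\eta$. In the other two cases we construct an algebraic surface $U_0\supset C$ and a morphism $\rho_0:U_0\to S'$ such that $(U_0,\rho_0)$ agrees with $(U,\rho)$ to first order along $C$. Then $\rho_0$ is a local biholomorphism along $C$, and the local maps $\rho_0^{-1}\circ\rho$ identify the germs $(U,C)$ and $(U_0,C)$ over $S'$.

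Suppose that $C$ is negative definite. It contracts to a normal surface singularity [G], which is isomorphic to the germ of an algebraic surface $B$ ([A2, Theorem 3.8], [A1]). So $(U,C)$ is the germ of an algebraic resolution of $B$ along its exceptional fiber. By Grothendieck's existence theorem, $\rho$ defines a morphism to $S'$ from the base change of this resolution to the completed local ring of $B$. By Artin's approximation theorem [A2, Theorem 1.12], this morphism agrees, modulo the square of the maximal ideal, with a morphism $\rho_0$ defined over an étale neighborhood in $B$. Let $\eta$ consist of generators of the maximal ideal.

Suppose that $C=\lambda^{-1}(0)$. Near $C$, the function $\lambda$ is a flat projective map to a disc. A relative projective embedding, together with $\rho$, defines a holomorphic arc in the Hilbert scheme of $\mathbb P^m\times S'$. By Artin's theorem there is an algebraic arc with the same $1$-jet. The corresponding flat family $U_0$ agrees with $U$ modulo $\lambda^2$. It has dimension two and the same tangent spaces as $U$ along $C$, so it is smooth there. Let $\rho_0$ be the projection to $S'$, and let $\eta$ be the parameter of the arc.

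In all cases $\eta$ is proper over a small ball. The image of the graph of $g$ under $(\eta,\rho,g)$ is a two-dimensional analytic subset of the product of this ball with $S'\times\mathbb P^1$. By the relative form of Chow's theorem, it is defined by equations that are polynomial in the projective variables. For dimension reasons, one of them does not vanish identically on $(\eta,\rho)(U)\times\mathbb P^1$. This is the required relation. $\square$

Whenever Lemma 3.2.1 applies to a lift of $h'$, Proposition 3.1.1 follows. Indeed, pull $\eta$ back to $V$, and let $\eta'$ consist of the elementary symmetric functions of the $G$-translates of each $\eta_i$. These descend to holomorphic germs at $0\in\mathbb C^N$ that vanish at $0$ and are algebraic over $\mathbb C(h)$. By Weierstrass division, $\mathbb C\{\eta\}$ is integral over $\mathbb C\{\eta'\}$.

### 3.3. Proof of Proposition 3.1.1

If $C=U$, then $U$ is compact and $g$ is algebraic over $\mathbb C(h)$. If $C$ is a point or a negative definite curve, Lemma 3.2.1 applies.

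Suppose that the intersection form of $C$ is not negative semidefinite. By the Perron–Frobenius theorem, there is an effective divisor with support $C$ that has positive degree on every $C_i$. Let $\sigma$ be its canonical section, measured in a metric of positive curvature. Then the sets $\{|\sigma|<r\}$, for small regular values $r$, are strictly pseudoconcave. By Andreotti's theorem, $g$ is algebraic over $\mathbb C(h)$.

In the remaining case, the kernel of the intersection form is generated by an effective divisor $D$ with support $C$, and $D$ is $G$-invariant. Shrink $U$ so that it retracts onto $C$, and shrink $V$ accordingly. Then $c_1(\mathcal O(D))=0$, so $\mathcal O(D)=\exp\nu$ for some $\nu\in H^1(U,\mathcal O)$. Summing the $G$-translates of $\hat h^*\nu$ and using (3.1.1), we see that $\hat h^*\mathcal O(|G|D)$ is trivial.

*Reduction to a trivial bundle on $C$.* On each $C_i$, the bundle $\mathcal O(|G|D)$ has a unique unitary flat connection. Matching flat sections at the nodes gives a local system $\mathbb L$ of rank one on $C$. By the maximum principle, a holomorphic trivialization of its pullback is flat on each irreducible component of $E$. Hence $\mathbb L$ pulls back to a trivial local system on $E$.

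Therefore $\hat h$ lifts, near $E$, to the connected covering $\hat U\to U$ defined by the kernel of the monodromy of $\mathbb L$. The image $\hat C$ of $E$ is a compact connected curve in the preimage of $C$, and this preimage is connected.

Suppose that $\hat C$ is not the whole preimage. Then the part of the pullback of $D$ supported on $\hat C$ has nonpositive degree on every component of $\hat C$, and negative degree on at least one. So $\hat C$ is negative definite, and Lemma 3.2.1 applies to $(\hat U,\hat C)$.

Otherwise the covering is finite. After replacing $D$ by a multiple, we may then assume that $\mathcal O(D)|_C$ is trivial. Changing $\nu$ by an element of $H^1(U,\mathbb Z)=H^1(C,\mathbb Z)$, we may also assume that $\nu|_C=0$.

*Reduction to a reduced divisor.* Let $m$ be a common multiple of the coefficients of $D$. Take the $m$th root $t$ of the canonical section of $\mathcal O(D)$ in the line bundle $\exp(\nu/m)$. Let $U_1$ be a component of the minimal resolution of the normalization of this cyclic cover. By the usual semistable reduction computation [BHPV, III.10], the divisor $C_1$ of $t$ is reduced and has simple normal crossings. The bundle $\mathcal O(C_1)|_{C_1}$ is trivial, because $\nu|_C=0$.

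Now apply Proposition 2.1.1. If $C_1$ has a strictly pseudoconcave neighborhood, Andreotti's theorem shows that $g$ is algebraic over $\mathbb C(h)$. Otherwise $C_1$ is the zero set of a holomorphic function. The norm of this function has zero set $C$, and Lemma 3.2.1 applies. $\square$

## 4. An example, and proofs of Theorems 1 through 4

### 4.1. The manifold $M$

Write $w=(a,b,c,t)\in\mathbb C^4$ and $x=a/b$. Consider the rational functions
$$u=x^2+b^4,\qquad v=x^3+cb^4,\qquad y=t+x .$$
Put $\kappa=1-2\theta ab-\theta^2b^8$, and define an algebraic holomorphic germ at $(\theta,w)=0$ by
$$\Gamma(\theta,w)=\Big((a+\theta b^7)\kappa^{1/4},\ \ b\kappa^{1/4},\ \ \frac{c-3\theta a^2-3\theta^2ab^7-\theta^3b^{14}}{\kappa},\ \ t-\theta b^6\Big).$$
It has real coefficients, and $\Gamma(0,w)=w$. It replaces $x$ by $x+\theta b^6$ and $b^4$ by $\kappa b^4$, and substitution shows that it preserves $u$, $v$ and $y$.

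Let $D=\partial_\theta\Gamma(0,\cdot)$, viewed as a vector field. Its last two components are $2abc-3a^2$ and $-b^6$. In the coordinates $(x,b,c,t)$,
$$b^{-2}D=b^4(\partial_x-\partial_t)-\tfrac12xb\,\partial_b+(2cx-3x^2)\partial_c .\tag{4.1.1}$$

We define
$$M=\{(z,\Gamma(i|z|^4,\sigma)):\ z\in\mathbb C,\ \sigma\in\mathbb R^4\ \text{small}\}\subset\mathbb C^5.$$
This is a generic real algebraic submanifold of codimension $4$. Its complexification is given by $w=\Gamma(i\theta,\sigma)$, $\tau=\Gamma(-i\theta,\sigma)$, with $\theta=z^2\chi^2$. Eliminating $\sigma$, we get
$$w=Q(\theta,\tau)=\tau+2i\theta D(\tau)+O(\theta^2),\qquad\text{equivalently}\qquad\tau=Q(-\theta,w).\tag{4.1.2}$$

In the coordinates $(z,\chi,\tau)$, the complexified CR and anti-CR fields are $\mathcal L=\partial_\chi-2z^2\chi\,(Q_\tau^{-1}Q_\theta)\cdot\partial_\tau$ and $\tilde{\mathcal L}=\partial_z$. Hence
$$[\tilde{\mathcal L},\mathcal L]=-4z\chi\,\big(2iD(\tau)+O(\theta)\big)\cdot\partial_\tau .\tag{4.1.3}$$
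So $M$ is Levi nondegenerate at generic points, and therefore holomorphically nondegenerate. Its generic orbits have dimension at least $3$. Since $u,v,y$ are independent and real on $M$, we have $q(M)=3$.

**Lemma 4.1.1.** *If $f$ is holomorphic near $0\in\mathbb C^4$ and $Df=0$, then $f$ is constant on the $t$-axis.*

*Proof.* Write $f(xb,b,c,t)=\sum_jf_j(x,c,t)b^j$. Each $f_j$ is a polynomial in $x$, and $f_0=f(0,0,c,t)$. By (4.1.1), the coefficient of $b^4$ in $b^{-2}Df$ is
$$-\partial_tf_0-2xf_4+(2cx-3x^2)\partial_cf_4=0 .$$
Setting $x=0$ gives $\partial_tf_0=0$. $\square$

**Lemma 4.1.2.** *Every biholomorphism of the germ $(M,0)$ onto itself has the form $(z\mu(w),G(w))$. Here $G$ has real coefficients, $G_*D$ is a multiple of $D$ by a unit, and $D(\mu/\bar\mu)=0$.*

*Proof.* Let $(F,G)$ be such a map. Its complexification preserves the line fields spanned by $\mathcal L$ and by $\tilde{\mathcal L}$. It therefore preserves the ideal generated by the coefficients of (4.1.3). The components of $D$ have no common factor, so the greatest common divisor of this ideal is $z\chi$.

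Thus $F\bar F$ is a unit times $z\chi$ on the complexification. The function $F$ vanishes at $0$ and, in the coordinates $(z,w,\chi)$, is independent of $\chi$. So $F$ is a unit times $z$.

The mapping equation is
$$G\big(z,Q(\theta,\tau)\big)=Q\big(F^2\bar F^2,\bar G(\chi,\tau)\big).$$
Setting $\chi=0$ gives $G(z,\tau)=\bar G(0,\tau)$. So $G$ depends only on $w$ and has real coefficients. The coefficient of $\chi^2$ then gives
$$z^2G'(\tau)D(\tau)=F(z,\tau)^2\,\bar F_\chi(0,\tau)^2\,D(G(\tau)).$$
Hence $F=z\mu(w)$, and $G_*D$ is a unit times $D$.

For $w=Q(\theta,\tau)$ we now have
$$G(w)=Q\big(\theta\mu(w)^2\bar\mu(\tau)^2,G(\tau)\big).$$
Replace $\theta$ by $-\theta$, which interchanges $w$ and $\tau$, and use (4.1.2). This gives
$$G(w)=Q\big(\theta\mu(\tau)^2\bar\mu(w)^2,G(\tau)\big).$$
The map $Q(\cdot,\tau)$ is injective near $0$ whenever $D(\tau)\ne0$. Therefore $(\mu/\bar\mu)^2$ has the same value at $w$ and at $\tau$. Differentiating in $\theta$ at $\theta=0$ gives $D(\mu/\bar\mu)=0$. $\square$

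### 4.2. The manifold $M'$

**Lemma 4.2.1.** *There is a holomorphic unit $s(w)$ at $0\in\mathbb C^4$ with the following properties.*

(i) $s\bar s=1$.

(ii) *$s(0,0,0,t)=s(0)e^{-i\alpha t}$ for some $\alpha>0$.*

(iii) *The germ $e(\theta,\sigma)=s(\Gamma(i\theta,\sigma))/s(\Gamma(-i\theta,\sigma))$ is algebraic.*

*Proof.* The function
$$\delta=v^2-u^3=2a^3bc-3a^4+b^8c^2-3a^2b^6-b^{12}$$
is a polynomial vanishing at $0$. For $\lambda$ near the interval $[1,2]$, put
$$r=\sqrt{\lambda+b^4},\qquad\rho=\sqrt{\lambda^3-\delta},$$
so that $u+\lambda=x^2+r^2$. Define
$$\Xi=\frac{v/\rho+x/r}{u+\lambda}-\frac x\rho=\frac{(cb^6-ab^5-\lambda ab)/\rho+ab/r}{a^2+b^2r^2}.\tag{4.2.1}$$

We claim that $\Xi$ is holomorphic for $(a,b,c)$ near $0$. On the hypersurface $a=\pm ibr$, with $b\ne0$, we have $x=\pm ir$ and $u=-\lambda$. So $v^2=\delta-\lambda^3=-\rho^2$. Since $v$ is close to $\mp i\lambda^{3/2}$, it follows that $v/\rho=\mp i=-x/r$. Hence the last numerator in (4.2.1) vanishes on both of the distinct smooth hypersurfaces $a=\pm ibr$. This proves the claim.

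Put
$$s(w)=\exp\Big(i\int_1^2\Big(\Xi-\frac t\rho\Big)d\lambda\Big).$$
The integral has real Taylor coefficients, which gives (i). Property (ii) holds with $\alpha=\int_1^2\lambda^{-3/2}d\lambda$.

To prove (iii), we work near a small real point with $ab\neq0$. There
$$\Xi-\frac t\rho=\frac1\rho\Big(\frac v{u+\lambda}-y\Big)+\frac{\partial}{\partial\lambda}\Big(2\arctan\frac rx\Big).$$
The first term depends only on $u,v,y$ and $\lambda$. Consequently $s$ is the product of a function of $(u,v,y)$ and the algebraic function $\ell_2/\ell_1$, where $\ell_\lambda=(x+ir)/(x-ir)$. The first factor is invariant under $\Gamma$, so it cancels in $e$. Thus $e$ is algebraic near this point, and hence everywhere. $\square$

Let $\Psi(z,w)=(zs(w),w)$ and $M'=\Psi(M)$. If $w=\Gamma(i\theta,\sigma)$ with $\theta$ and $\sigma$ real, then $|s(w)|^2=e(\theta,\sigma)$ by (i). So $M'$ consists of the points $(z',\Gamma(i\theta,\sigma))$ with $\theta,\sigma$ real and
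$$\theta\,e(\theta,\sigma)^2=|z'|^4 .$$
Since $e(0,\sigma)=1$, this equation determines $\theta$ as an algebraic function of $(|z'|^4,\sigma)$. Therefore $M'$ is real algebraic.

**Proposition 4.2.2.** *No algebraic biholomorphism maps $(M,0)$ onto $(M',0)$.*

*Proof.* Suppose that $H$ is one, and apply Lemma 4.1.2 to $\Psi^{-1}\circ H$. We get
$$H=(z\,m(w),G(w)),\qquad m=\mu\cdot(s\circ G),$$
with $m$ and $G$ algebraic. Since $G$ has real coefficients and $\bar s=1/s$,
$$(m/\bar m)\circ G^{-1}=k\,s^2,\qquad k=(\mu/\bar\mu)\circ G^{-1}.$$
The left side is algebraic. By Lemma 4.1.2, $Dk=0$, so by Lemma 4.1.1 the unit $k$ is constant on the $t$-axis. Restricting to that axis, we conclude that $e^{-2i\alpha t}$ is algebraic. This is a contradiction. $\square$

*Remark 4.2.3.* Adding variables on which $\Gamma$ acts trivially changes none of these proofs. This gives examples in $\mathbb C^N$ for every $N\ge5$.

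### 4.3. Proofs of Theorems 1 through 4

We begin with an observation used for both Theorems 1 and 2. Let $M$ be generic. Let $H$ be a nonalgebraic germ, with $\operatorname{Jac}H\not\equiv0$, sending $M$ into a real algebraic set $A'$ of dimension $\dim M$. Choose $p'\in M$ where Corollary 1.3.2 applies to $f=H$, where $H$ is biholomorphic, and where the germ of $A'$ at $H(p')$ equals $H(M)$. Then
$$X=(dH)^{-1}\,\partial_\epsilon H_\epsilon|_{\epsilon=0}$$
is a nonzero element of $\mathfrak{hol}(M,p')$. If $r>0$, then $iX\in\mathfrak{hol}(M,p')$ as well, and $M$ is holomorphically degenerate.

**Proof of Theorem 1.** Conditions (1) and (2) imply (P) by [BER1, Theorem 1]. Suppose that (3) holds. Then $A$ is generic at its CR points, since otherwise some nonzero holomorphic vector field would vanish on $A$. These points are dense in $A_{\rm reg}$, so the observation above gives (P).

Now suppose that neither alternative holds. If (1) fails, or if $A$ is nowhere generic, then [BER1, Theorem 3] gives the required map. Otherwise $A$ is generic outside a proper algebraic subset, and is nowhere minimal.

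Since (3) fails, we can choose a point $p$ where $A$ is generic and its orbit has maximal dimension, together with $X\in\mathfrak{hol}(A,p)$ such that $X(p)\ne0$. By [BER1, Lemma 3.4.1], there is an algebraic holomorphic germ $u$, real on $A$, with $u(p)=0$ and $du(p)\ne0$. Choose a real algebraic arc $\gamma$ in $A$ through $p$ with $u(\gamma(s))=s$. Choose linear coordinates with $(XZ_1)(p)=1$.

The function $j(s,t)=\operatorname{Re}Z_1(\exp(tX)\gamma(s))$ satisfies $j_t(0,0)=1$. So there is a real analytic function $\varphi(s)=O(s^2)$ with
$$j(s,\varphi(s))=j(s,0)+s^2e^s .$$
The map $H(Z)=\exp\big(\varphi(u(Z))X\big)(Z)$ is tangent to the identity at $p$. It sends $A$ into itself, because $\varphi(u)$ is real on $A$. It is not algebraic, because $\operatorname{Re}H_1(\gamma(s))$ is not. $\square$

**Proof of Theorem 2.** Take $p=0$. By hypothesis, every holomorphic element of $\mathbf K_0$ is constant, since its real and imaginary parts with respect to $*$ are. Proposition 3.1.1 and Lemma 1.1.2 then give $\mathbf K=\mathbf K_0$. So $m=0$ in §1.3. If $H$ were not algebraic, we would have $r>0$, and $M$ would be holomorphically degenerate by the observation above. $\square$

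**Proof of Theorem 3.** We use Popescu's nested approximation theorem [P], as stated in [M1, §2]. Consider polynomial equations whose coefficients are real algebraic power series in $(t,Z)$. Suppose they have a formal solution in which certain unknowns depend only on $t$. Then this solution can be approximated, to any order, by algebraic solutions in which the same unknowns depend only on $t$.

Assume first that $M$ is generic, $q\le2$ and $p=0$. Given $f$, choose $g$, the $R_j$ and $\Delta$ as in §1.3. Write $g_i=A_i/B_i$, where $A_i$ and $B_i$ have real coefficients.

Apply Proposition 3.1.1 to each $g_i$, collect the resulting germs $\eta$, and pass to real and imaginary parts. We obtain real holomorphic elements $\eta$ of $\mathbf K_0$, vanishing at $0$, and nontrivial finite relations
$$\sum_{\alpha,l}a_{i\alpha l}(\eta)\,h^\alpha g_i^{\,l}=0,\qquad a_{i\alpha l}\in\mathbb R\{t\}.$$
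After the denominators of $h$ and $g$ are cleared, these relations take the form
$$\sum_{\alpha,l}a_{i\alpha l}(t)\,p_{i\alpha l}(Z,A_i,B_i)=\sum_kU_{ik}(t,Z)\,\big(t_k-\eta_k(Z)\big).$$
Here the $p_{i\alpha l}$ are polynomials in $A_i,B_i$ whose coefficients are algebraic power series.

Add the equations $R_j(Z,A/B,f',f_j)=0$, also cleared of denominators and split into real and imaginary coefficients. Apply Popescu's theorem, with the $a_{i\alpha l}$ depending only on $t$. Then substitute $t=\eta(Z)$. We obtain algebraic series $\tilde f,\tilde A,\tilde B,\tilde a$ that agree with $f,A,B,a$ to as high an order as we wish.

If the order is high enough, the $\tilde B_i$ and the leading coefficients of the relations remain nonzero. Then $\tilde g_i=\tilde A_i/\tilde B_i$ is algebraic over $\mathbf K$. Since $\mathbf K$ is a field of constants, $\tilde g_i$ belongs to $\mathbf K$. It has real coefficients, so it is real on $M$. For high order we also have $\Delta(\tilde g,\tilde f,\tilde f^*)\ne0$. By Proposition 1.3.1, $\tilde f$ satisfies every relation over $\mathbf N$ that $(f,f^*)$ satisfies. In particular, its graph over $M$ lies in $S$.

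If $M$ is CR but not generic, choose algebraic coordinates in which its intrinsic complexification is $\{Z''=0\}$. Approximate $f|_{Z''=0}$ as above, and add a Taylor polynomial of $f-f|_{Z''=0}$.

Next, suppose that $q(M)$ equals the CR codimension. Then all orbits have the same dimension, and [M1, Theorem 1.1] applies. If the CR codimension is at most $3$, or if $N\le4$, then either this case occurs or $q(M)\le2$.

Finally, the approximation property implies the assertion about equivalence. Let $H:(M,p)\to(M',p')$ be a biholomorphism, and let $A'$ be the real Zariski closure of the germ $M'$. The complexification of $M'$ is an irreducible component of the germ of the complexification of $A'$. Choose a holomorphic function that vanishes on the other components but not on this one. Let $\tilde H$ be an algebraic approximation of $H$, of high order, that sends $M$ into $A'$. Then $\tilde H$ is a biholomorphism, and the pullback of the chosen function to $\mathcal M$ is nonzero. Since $\mathcal M$ is irreducible, $\tilde H$ maps $M$ onto $M'$. $\square$

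**Proof of Theorem 4.** The manifolds $M$ and $M'$ of §§4.1–4.2 have the stated dimension and nondegeneracy properties. They are equivalent under $\Psi$, and by Proposition 4.2.2 they are not algebraically equivalent. By the preceding paragraph, $M$ cannot have the Nash–Artin approximation property. $\square$
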